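# Lace expansion in four dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that for every $d\ge4$ and small repulsion $\beta$, the critical Green's function of discrete-time weakly self-avoiding walk lies between $1-C\beta$ and $1$ times that of simple random walk. The main new case is the critical dimension $d=4$. The proof is a lace expansion in which two vertices of each diagram are renormalised by a non-intersection probability. It uses no field theory.

## 1. Introduction

Brydges and Spencer [BS85] introduced the lace expansion to prove that weakly self-avoiding walk (WSAW) is diffusive when $d>4$. Its Green's function is now well understood in these dimensions. Bolthausen, van der Hofstad and Kozma [BHK18] gave a short proof that at criticality it is at most twice that of simple random walk, and that the ratio is $1+O(\beta)$. Asymptotic formulas are proved in [H08, S22, LS24], of which the first and last cover strictly self-avoiding walk. Near-critical decay is treated in [S23, LS26], and [DP24, DMPS26] give approaches that avoid the lace expansion. All these results on self-avoiding walk require $d>4$, where the bubble diagram is finite.

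In four dimensions the bubble diverges logarithmically. Bauerschmidt, Brydges and Slade [BBS15a] proved $|x|^{-2}$ decay for *continuous-time* WSAW by a renormalisation group analysis of a supersymmetric field theory. Iagolnitzer and Magnen [IM94] treated a variant of the Edwards model. Neither work covers the discrete-time (Domb–Joyce) model of [BS85, BHK18]. For that model the $|x|^{-2}$ bound is expected, see [DP24], but to our knowledge it has not been proved.

We prove it here, and we replace the constant $2$ of [BHK18] by the optimal constant $1$. We expand the *derivative* of the Green's function in the fugacity. Both ends of each diagram can then be resummed into probabilities, which removes the logarithmic divergences. Moreover, a vertex at scale $r$ carries the probability that four walks avoid each other in a certain pattern, and we show that this is $O(1/(\beta\log r))$. Two such factors make the contributions of the different scales summable.

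Several ingredients are borrowed. The bootstrap is due to Slade [S87], and the Banach algebra is a variant of that in [BHK18]. Expanding after an initial segment of the walk goes back to Lawler [L89]. The view of four-dimensional intersection probabilities as a running coupling constant comes from [A85, FF85]; see also [L91, AD21]. Varying the fugacity to move between scales is central in [DMPS26].

## 2. Precise definitions and statement of the theorem

A path is a nearest-neighbour sequence $\gamma=(\gamma_0,\dots,\gamma_n)$ in $\mathbb Z^d$, of length $|\gamma|=n$. Put
$$w(\gamma)=\lambda^{|\gamma|}(1-\beta)^{\#\{s<t:\ \gamma_s=\gamma_t\}},\qquad G^{\rm saw}_\lambda(x)=\sum_{\gamma:0\to x}w(\gamma),\qquad \chi(\lambda)=\sum_xG^{\rm saw}_\lambda(x),$$
and $\lambda_c=\sup\{\lambda:\chi(\lambda)<\infty\}$. Let $D$ be the step distribution of simple random walk and $G^{\rm rw}=\sum_{n\ge0}D^{*n}$.

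**Theorem.** *Let $d\ge4$. There are $\beta_0>0$ and $C<\infty$ such that for $0<\beta<\beta_0$,*
$$(1-C\beta)\,G^{\rm rw}(x)\le G^{\rm saw}_{\lambda_c}(x)\le\Big(1-\frac\beta{4d}\Big)G^{\rm rw}(x)\qquad\forall x\in\mathbb Z^d.$$
*For $d=4$, moreover, $|x|^2G^{\rm saw}_{\lambda_c}(x)$ converges to a positive limit as $|x|\to\infty$.*

**Remark.** Thus $G^{\rm saw}_{\lambda_c}\le G^{\rm rw}$, and no smaller constant works for all small $\beta$. For $d\ge5$ this is a short deduction from [BHK18]. Almost all of the paper concerns $d=4$.

## 3. Proof

Write $G=G_\lambda=G^{\rm saw}_\lambda$, $S_\mu=\sum_n\mu^nD^{*n}$, $S=S_1=G^{\rm rw}$ and $\langle x\rangle=\max(|x|,1)$. Constants $C,c>0$ depend only on $d$ and on any indicated parameters, and $\beta$ is always small. "Symmetric" means invariant under permutations and sign changes of the coordinates. For $\lambda<\lambda_c$ set
$$\xi=\sqrt\chi,\qquad\nu=\chi^{-1}+2d\lambda,\qquad\mu=2d\lambda/\nu,\qquad\text{so that}\quad1-\mu=\frac1{\nu\xi^2}.$$
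We have
$$\frac1{2d-\beta}\le\lambda_c\le\frac1d,\qquad\lim_{\lambda\uparrow\lambda_c}\chi=\infty,\qquad1\le\nu\le1+2d\lambda\beta G(e_1).\tag1$$
The bounds on $\lambda_c$ come from penalising only immediate reversals, and from counting only directed paths. The divergence of $\chi$ follows from submultiplicativity. For the last claim, remove the first step of a path and use $1-\beta n\le(1-\beta)^n\le1$ for its $n$ returns to the origin. This gives $1+2d\lambda\chi(1-\beta G(e_1))\le\chi\le1+2d\lambda\chi$. In particular $\nu\le3$.

Now let $d=4$ and
$$h_r(x)=\langle x\rangle^{-2}(1+|x|/r)^{-3}.$$
We use the following standard facts [LL10]: the local limit theorem; $D^{*n}(x)\le Cn^{-2}e^{-c|x|^2/n}$; $S(x)\asymp\langle x\rangle^{-2}$, with $|x|^2S(x)$ convergent; and differences of $S$ of order $k\le3$ are $O(\langle x\rangle^{-2-k})$. They imply that $S_\mu$ satisfies the three bounds in (2) below (for the gradient, see the start of Section 5).

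Define
$$f(\lambda)=\sup_x\frac{|G(x)-S_\mu(x)|}{h_\xi(x)}+\sup_x\,\langle x\rangle^3|\nabla(G-S_\mu)(x)|.$$
Call $\lambda<\lambda_c$ *good* if $f\le f_0$ on $[0,\lambda]$. Here $f_0$ is an absolute constant, small enough that every good $\lambda$ satisfies
$$G\le Ch_\xi,\qquad|\nabla G(x)|\le C\langle x\rangle^{-3},\qquad G(x)\ge c\langle x\rangle^{-2}\ \text{ if }\xi\ge2\text{ and }|x|\le\xi.\tag2$$

**Lemma 1 (Lace expansion analysis).** *Let $d=4$ and let $\lambda$ be good. There is $\rho\in\ell^1(\mathbb Z^4)$ with*
$$G*\big(\nu(\delta_0-\mu D)-\rho\big)=\delta_0.\tag3$$
*Further, $\rho*S=\sum_{j\ge1}\sum_{n\ge2}E_{j,n}$, where $E_{j,n}=0$ if $2^{j-1}\ge\xi$, and*
$$|E_{j,n}(y)|\le\frac{(C\beta)^n}{(1+\beta j)^{3/2}}\,\langle y\rangle^{-4}\min\Big\{\Big(\frac{\langle y\rangle}{2^j}\Big)^{1/20},\frac{2^j}{\langle y\rangle}\Big\},\qquad\sum_yE_{j,2}(y)\le0.\tag4$$

**Lemma 2 (Deconvolution).** *Let $d=4$.*

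*(a) If $\lambda$ is good, then $f(\lambda)\le C\beta$.*

*(b) If every $\lambda<\lambda_c$ is good, then $8\lambda_cG_{\lambda_c}\le(1+C\beta^2)S$, and $G_{\lambda_c}(x)/S(x)$ converges as $|x|\to\infty$.*

*Proof of the theorem given Lemmas 1 and 2.* Let $d=4$. We have $f(0)=0$. Also $f$ is continuous on $[0,\lambda_c)$, because $G$ and $S_\mu$ decay exponentially, locally uniformly in $\lambda$. Take $\beta$ so small that $C\beta<f_0$ in Lemma 2(a). Then $f$ can never reach $f_0$, so every $\lambda<\lambda_c$ is good. Letting $\lambda\uparrow\lambda_c$ in Lemma 2(a) gives the lower bound. Lemma 2(b) gives the limit, and also
$$2d\lambda_cG_{\lambda_c}\le(1+C\beta^2)S.\tag5$$
Since $(2d\lambda_c)^{-1}\le1-\beta/(2d)$ by (1), the upper bound follows.

For $d\ge5$ we use three facts from [BHK18] (the theorem, the proof of Lemma 1, and Lemma 5), valid for small $\beta$ and $\lambda<\lambda_c$.

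- $G\le2S$.
- $G*(\delta_0-2d\lambda D-\Pi)=\delta_0$, where $\Pi$ is symmetric and $|\Pi(x)|\le C\beta^2|x|^{6-3d}$ for $x\ne0$. (Laces with one edge contribute only at $0$.)
- If $\rho$ is symmetric, $\sum\rho=0$ and $|\rho(x)|\le\langle x\rangle^{-d-4}$, then $g=\rho*S_\mu$ satisfies $\sum|g|\le C$ and $|g(x)|\le C\langle x\rangle^{-d}$, uniformly in $\mu\in[0,1]$.

Put $\rho=\Pi-(\sum\Pi)\delta_0$. Then (3) holds and $|\rho(x)|\le C\beta^2\langle x\rangle^{-d-4}$. Hence $|\nu G-S_\mu|=|G*\rho*S_\mu|\le C\beta^2S$. Letting $\lambda\uparrow\lambda_c$ gives (5). It also gives the lower bound, since $\nu\le1+C\beta$. ∎

## 4. Proof of Lemma 1, with four arms

Throughout this section $d=4$ and $\lambda$ is good, and hence so is every smaller parameter. Put $L(r)=1+\beta\log r$. A *free arm* is a random path from a given point with law $\mathbb P=w/\chi$, and $\mathbb E$ denotes expectation over independent free arms.

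### 4.1. The expansion

We use the lace expansion in its inclusion–exclusion form (cf. [MS93]). A *contact* of paths $\alpha,\alpha'$ is a pair of times $(s,t)$ with $\alpha_s=\alpha'_t$. Order contacts by $t$, and then by $s$. For any finite set $\mathcal C$ of contacts,
$$1-(1-\beta)^{|\mathcal C|}=\sum_{c\in\mathcal C}\beta(1-\beta)^{\#\{c'\in\mathcal C:\ c'<c\}}.\tag6$$

Let $\omega$ start at the endpoint of a path $A$. Let $\mathcal C$ be the set of their contacts with $s<|A|$ and $t\ge1$, and put $I(A,\omega)=(1-\beta)^{|\mathcal C|}$. Then $w(A\circ\omega)=w(A)w(\omega)I(A,\omega)$. Let $H(A,\omega)$ be the part of the sum in (6) coming from contacts with $t=|\omega|$. Cutting $\omega$ at time $t$ gives
$$w(\omega)I(A,\omega)=w(\omega)-\sum_{\omega=\eta\circ\omega'}w(\eta)H(A,\eta)\,w(\omega')I(\eta,\omega').$$
Iterating, with $\eta_0=A$,
$$w(\omega)I(A,\omega)=\sum_{N\ge0}(-1)^N\!\!\sum_{\omega=\eta_1\circ\dots\circ\eta_N\circ\omega'}\!\!\mathrm{wt}\cdot w(\omega'),\qquad\mathrm{wt}=\prod_{i=1}^Nw(\eta_i)H(\eta_{i-1},\eta_i).\tag7$$

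We call $(\eta_1,\dots,\eta_N)$ a *chain* from $A$, and write $z_i$ for the endpoint of $\eta_i$. Define
$$\Gamma_A=\sum_{N\ge0}(-1)^N\sum_{\text{chains}}\mathrm{wt}\cdot\delta_{z_N},$$
and let $\bar\Gamma_A$ be the same sum without signs. Once convergence is known, (7) gives
$$\sum_{\omega\text{ ends at }x}w(\omega)I(A,\omega)=\Gamma_A*G(x),\qquad\sum_x\Gamma_A(x)=\mathrm{Es}(A):=\mathbb E\,I(A,\omega)\in[0,1].\tag8$$

To bound a chain, write each $H$ as a sum over contacts and cut each $\eta_i$ where $\eta_{i+1}$ ends. We call the resulting paths *lines*. They join $z_{i-1}z_{i+1}$ and $z_iz_{i+1}$ for $1\le i<N$, and one more joins $z_{N-1}z_N$. If we drop the interactions between lines, each line contributes a factor $G$.

The *ladder* on $x_1,\dots,x_n$, for $n\ge2$, has the lines $x_ix_{i+1}$ and $x_ix_{i+2}$, an extra copy of $x_1x_2$, and an extra copy of $x_{n-1}x_n$. Write $x_e$ for the displacement along the line $e$.

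**Lemma 3.** *Let $0<\kappa\le1/10$, and let exponents $a_e$ satisfy $\sum a_e^+\le\kappa$ and $\sum a_e^-\le\kappa/4$. For $i<i'$, summing over ladders modulo translation,*
$$\sum_{x_{i'}-x_i=u}\langle x_2-x_1\rangle^\kappa\langle x_n-x_{n-1}\rangle^\kappa\prod_e\langle x_e\rangle^{-2+a_e}\le C_\kappa^n\langle u\rangle^{-6+2\kappa+\sum a_e}.$$

*Proof.* We use the elementary bound
$$\sum_v\langle v\rangle^{-4+b}\langle v-p\rangle^{-4+b'}\le C\langle p\rangle^{-4+b+b'}\qquad(b,b'>0,\ b+b'<4),\tag9$$
with $C$ locally uniform in $b,b'$. We also need that, if $\kappa/4\le c\le b\le\frac12$, $|a|,|a'|\le\frac12$ and $a+a'+c\ge0$, then
$$\sum_v\langle v\rangle^{-4+b}\langle v-p\rangle^{-2+a}\langle v-q\rangle^{-2+a'}\le C_\kappa\langle p\rangle^{-2+b+a}\langle q\rangle^{-2+a'+c}\langle p-q\rangle^{-c}.\tag{10}$$

To see (10), let $M=\max(\langle p\rangle,\langle q\rangle)$. Suppose first that $|p-q|\ge M/2$. Each $v$ is at distance at least $M/4$ from $p$ or from $q$. So (9) bounds the sum by a constant times
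$$M^{-2+a'}\langle p\rangle^{-2+b+a}+M^{-2+a}\langle q\rangle^{-2+b+a'},$$
which suffices because $0\le c\le b$. Suppose next that $|p-q|<M/2$. The terms with $|v|\notin[M/4,2M]$ give $O(M^{-4+b+a+a'})$. In the other terms, use $\langle v\rangle\asymp M$, insert $1\le C(M/\langle v-p\rangle)^{a+a'+c}$, and apply (9). This proves (10).

If $i'<n$, sum over $x_n$ using (9). The result is a ladder with one vertex fewer, whose exponents satisfy the same hypotheses and have the same total. The same applies to $x_1$ if $i>1$. So assume $i=1$, $i'=n\ge3$ and $x_n=0$; the case $n=2$ is trivial.

Write $a(k,l)$ for the exponent of the line $x_kx_l$. Let $b_k$ be $\kappa$ plus the sum of $a_e$ over lines with both ends among $x_k,\dots,x_n$. Let $c_{n-1}=0$. For $k<n-1$, let $c_k$ be $\kappa/4$ plus the sum of $a_e^-$ over lines with an end among $x_{k+1},\dots,x_n$. Thus $c_k\le\kappa/2$ and $b_k\ge3\kappa/4$.

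We claim that after summing over $x_{k+1},\dots,x_{n-1}$, the factors involving $x_{k+1},\dots,x_n$ are replaced by at most
$$C_\kappa^{n-k}\langle x_k\rangle^{-4+b_k}\langle x_{k-1}\rangle^{-2+a(k-1,k+1)+c_k}\langle x_k-x_{k-1}\rangle^{-c_k}.$$
This holds for $k=n-1$. For $k\ge3$, the step from $k$ to $k-1$ is (10) with $b=b_k$, $c=c_{k-1}$, $a=a(k-1,k)-c_k$ and $a'=a(k-2,k)$. Finally, at $k=2$ the exponent of $\langle x_2-x_1\rangle$ is at least $-4+\kappa/2$. We sum over $x_2$ using (9). ∎

The lines of a chain, together with two extra lines $z_0z_1$, form the ladder on $z_0,\dots,z_N$. Lemma 3 with $\kappa=1/10$, applied to the pair $z_0,z_1$, therefore gives
$$\sum_{\text{chains with }N\text{ pieces}}\mathrm{wt}\le|A|(C\beta)^N\qquad(N\ge1).\tag{11}$$
This justifies (8).

### 4.2. Short and long paths

Let $G^{\le\tau}$ and $G^{>\tau}$ be the contributions to $G$ of paths of length at most $\tau$ and more than $\tau$. We record that, for $r\ge2$,
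$$h_r*G(x)\le C\log r\cdot\min\{1,r^2\langle x\rangle^{-2}\}.\tag{12}$$

**Lemma 4.** *(a) If $\lambda'<\lambda$ and $\xi'=\xi(\lambda')$, then $1-\lambda'/\lambda\le CL(\xi')/\xi'^2$.*

*(b) If $\tau\ge2$ and $r=C\sqrt{\tau\log\tau}$, then $G^{\le2\tau}\le Ch_r$ and $G^{>\tau}\le C\tau^{-1}\log\tau$.*

*Proof.* Part (a) is the bubble inequality of [BFF84]. The derivative $(\lambda\chi)'=\sum_\gamma(|\gamma|+1)w(\gamma)$ is the total weight of two paths from a common point, with a factor $1-\beta$ for each contact at positive times. Apply (6) to these contacts in the reverse order, and keep only the interaction between the parts after the selected contact. This gives
$$\chi^2\le(\lambda\chi)'\Big(1+\beta\sum_zG(z)^2\Big)\le C(\lambda\chi)'L(\xi).$$
Hence $d\log\chi/d\log\lambda\ge c\chi/L(\xi)$ once $\chi$ exceeds a constant. Integrating proves (a), which is trivial for bounded $\xi'$.

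For (b), take $\lambda'=(1-1/\tau)\lambda$, so that $\xi'\le r$ by (a). Then $G^{\le2\tau}\le CG_{\lambda'}\le Ch_r$. Also
$$G^{>\tau}\le2(G_\lambda-G_{\lambda'})\le16(\lambda-\lambda')\,G_{\lambda'}*D*G_\lambda,$$
as one sees by factorising $\lambda^n-\lambda'^n$ and cutting the path. Now use (12). ∎

### 4.3. The two ends of a line

Write $\gamma|_\tau$ for the first $\lfloor\tau\rfloor$ steps of $\gamma$ (all of it, if it is shorter), modulo translation. Write $\bar\gamma$ for the reversal of $\gamma$, and put $\tilde h(x)=\langle x\rangle^{-2}(1+|x|/\xi)^{-2}$. The next lemma says that the ends of a long line look like independent free arms.

**Lemma 5.** *Let $0<\varepsilon\le1/10$, and let $\beta$ be small depending on $\varepsilon$. If $\tau\ge2$, $|x|^2\ge\tau^{1+\varepsilon}$ and $0\le F\le1$, then*
$$\Big|\sum_{\gamma:0\to x}w(\gamma)F(\gamma|_\tau,\bar\gamma|_\tau)-G(x)\,\mathbb EF(\omega|_\tau,\omega'|_\tau)\Big|+G^{\le2\tau}(x)\le C_\varepsilon\tau^{-\varepsilon/15}\tilde h(x).$$

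*Proof.* In this proof constants may depend on $\varepsilon$. We may take $\tau$ to be a large integer. Let $r$ be as in Lemma 4, $\kappa=\varepsilon/100$ and $M=\tau^{2\kappa}$. Below, $A$ runs over paths from $0$ with $\tau\le|A|<2\tau$. Put $\bar\Gamma=\tau^{-1}\sum_Aw(A)\bar\Gamma_A$. We first show that
$$\sum_u\bar\Gamma(u)\le CM,\qquad\bar\Gamma(u)\le CMr|u|^{-5}\quad\text{for }|u|\ge r.\tag{13}$$

Cut $A$ at $z_1$ and bound each of its two parts by $Ch_r$. This gives $\bar\Gamma\le C\tau^{-1}h_r*k$, where $k$ accounts for the chain and the second part of $A$. The terms $N=0,1$ contribute at most $C\log r\cdot\delta_0$ to $k$. For $N\ge2$, summing over $z_0$ produces a ladder on $z_1,\dots,z_N$ in which one copy of $z_1z_2$ is replaced by $h_r*G$. We use (12) and Lemma 3, first for the pair $z_1,z_2$ and then for the pair $z_1,z_N$:
$$\sum_yk(y)\le C\log r\sum_y\min\{\langle y\rangle^2,r^2\}\langle y\rangle^{-6+2\kappa}\le Cr^{2\kappa}\log r,$$
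$$k(y)\le Cr^2\log r\,|y|^{-6+2\kappa}\qquad(y\ne0).$$
Since $\sum h_r\le Cr^2$, these give (13).

Let $\Lambda(x)=r^{1/2}\langle x\rangle^{-5/2}$, so that $h_r\le\Lambda$. Split the sums below at $|u|=|x|/2$, and use (2) and (13). For $|x|\ge2r$ we get
$$\bar\Gamma*\Lambda(x)+\sum_u\bar\Gamma(u)|G(x-u)-G(x)|\le CM\Lambda(x).\tag{14}$$

Write $G^F(x)$ for the sum over $\gamma$ in the lemma. Suppose first that $F$ depends only on its first argument, and let $\Gamma^F=\tau^{-1}\sum_Aw(A)F(A|_\tau)\Gamma_A$. A path of length at least $2\tau$ has exactly $\tau$ decompositions $A\circ\omega$, and a shorter path has at most $\tau$. So (8) gives
$$|G^F-\Gamma^F*G|\le G^{\le2\tau}\le Ch_r.\tag{15}$$
Summing over $x$ gives $|\mathbb EF-\sum\Gamma^F|\le Cr^2/\chi$. Also $r^2\chi^{-1}G(x)\le Cr^2\langle x\rangle^{-4}\le C\Lambda(x)$ for $|x|\ge r$. Together with (14), this yields
$$|G^F(x)-G(x)\,\mathbb EF|\le CM\Lambda(x)\tag{16}$$
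for $|x|\ge2r$. For $|x|<2r$, (16) holds because $G\le C\Lambda$ there. By reversal, (16) also holds for functions of the second argument alone.

For general $F$, decompose $\gamma=A\circ\omega$ as before and apply (7). Replace $\bar\gamma|_\tau$ by $\bar\omega'|_\tau$, where $\omega'$ is the remainder in (7). The two differ only if $|\omega'|<\tau$, so the cost is at most $\bar\Gamma*G^{\le2\tau}$. Now sum over $\omega'$ using (16). With $F_1=\mathbb EF(\cdot,\omega'|_\tau)$, (14)–(16) give, for $|x|\ge2r$,
$$G^F(x)=\Gamma^{F_1}*G(x)+O(M^2\Lambda(x))=G(x)\,\mathbb EF_1+O(M^2\Lambda(x)).$$
When $|x|^2\ge\tau^{1+\varepsilon}$, we have $|x|\ge2r$ and $M^2\Lambda(x)\le C\tau^{-\varepsilon/5}|x|^{-2}$. The left side in the lemma is also at most $Ch_\xi(x)$. Take the geometric mean of these two bounds with weights $1/3$ and $2/3$. ∎

Lemma 5 extends to any bounded number of lines $e$ with $|x_e|^2\ge\tau^{1+\varepsilon}$, by treating one line at a time. The error is then $C_\varepsilon\tau^{-\varepsilon/15}\prod_e\tilde h(x_e)$, and $F$ may also depend on some free arms.

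### 4.4. Four arms

For four paths $\omega^1,\dots,\omega^4$ from a common point, let $\phi_\tau$ be the product of a factor $1-\beta$ for each of the following:

- each contact at times in $[1,\tau]^2$ of the pairs $(\omega^1,\omega^2)$, $(\omega^1,\omega^3)$, $(\omega^2,\omega^3)$ and $(\omega^3,\omega^4)$;
- each return of $\omega^1$ or $\omega^3$ to the common point at a time in $[1,\tau]$.

Put $p(\tau)=\mathbb E\phi_\tau$. This is non-increasing in $\tau$.

This pattern is the one produced by (6). Given a contact $(s,t)$ of $\alpha,\alpha'$, let arms 1 and 2 be the parts of $\alpha$ before and after $s$. Let arms 3 and 4 be the parts of $\alpha'$ before and after $t$. All four are oriented away from the contact. Then $w(\alpha)$ supplies the pair $(1,2)$, and $w(\alpha')$ supplies $(3,4)$. The earlier contacts supply $(1,3)$, $(2,3)$ and the returns. We write $\phi^z_\tau$ for the factor so obtained at a vertex $z$.

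**Lemma 6.** *For $1\le\tau\le\xi$ we have $p(\tau)\le C/L(\tau)$.*

*Proof.* Fix $\varepsilon\in(0,1/10]$ and let $\tau_0$ be large depending on $\varepsilon$. Put $T=\log\tau_0$ and $\tau_i=\tau_0^{1+i\varepsilon}$, and suppose $\tau_6\le\xi$. Call a quantity *negligible* if it is at most $C_\varepsilon\tau_0^{-c_\varepsilon}$. We show that, with $c_1,C_1$ independent of $\varepsilon$,
$$p(\tau_6)\le p(\tau_2)-c_1\beta\varepsilon T\,p(\tau_2)^2+C_1(\beta\varepsilon T)^2p(\tau_0)^3+\text{negligible}.\tag{17}$$

Let $\alpha,\alpha'$ be arms 1 and 2 at the origin. Let $\mathcal C$ be the set of their contacts in $[1,\tau_6]^2\setminus[1,\tau_2]^2$, so that $\phi_{\tau_6}\le\phi_{\tau_2}(1-\beta)^{|\mathcal C|}$. Apply (6), keeping only the contacts with $s,t>2\tau_2$ located in
$$\mathcal A=\{z:\tau_4\le|z|^2\le\tau_5\}.$$
We only decrease their weights if we also count the earlier contacts with $s'>\tau_6$. Cutting $\alpha=\zeta\circ\omega$ and $\alpha'=\zeta'\circ\omega'$ at the selected contact gives
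$$p(\tau_2)-p(\tau_6)\ge\beta\sum_{z\in\mathcal A}\ \sum_{\substack{\zeta,\zeta':0\to z\\2\tau_2<|\zeta|,|\zeta'|\le\tau_6}}w(\zeta)w(\zeta')\,\mathbb E\big[\phi^0_{\tau_2}\phi^z_{\tau_2}Q\big].$$
The expectation is over $\omega,\omega'$ and the other two arms at the origin. The factor $Q$ accounts for the remaining contacts, which belong to the four pairs
$$(\zeta,\omega),\qquad(\zeta',\omega'),\qquad(\omega,\zeta'),\qquad(\zeta,\zeta').$$
Two properties follow from the construction.

- (P1) No contact in $Q$ has both times within $\tau_2$ steps of $z$. No contact of $(\zeta,\zeta')$ in $Q$ has both times within $\tau_2$ steps of $0$.
- (P2) For each of the four pairs, every contact at times other than the ends at $0$ and $z$ is counted in $\phi^0_{\tau_2}\phi^z_{\tau_2}Q$.

Write $Q=Q_1Q_2Q_3Q_4$ according to the pair, and use $Q\ge1-\sum_i(1-Q_i)$.

*The term $1$.* By Lemmas 4(b) and 5, removing the restrictions on $|\zeta|,|\zeta'|$ has negligible cost. By Lemma 5, the term then equals $\beta p(\tau_2)^2\sum_{\mathcal A}G(z)^2$ up to a negligible error. By (2), $\sum_{\mathcal A}G(z)^2\ge c\varepsilon T$. This gives the second term on the right of (17).

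*The terms $1-Q_i$.* Apply (6) again and cut at the new contact, located at $z'$. For the first three pairs we get lines $0z$ and $0z'$ and two lines $zz'$. For the last pair we get two lines $0z'$ and two lines $zz'$. There are three cases.

(i) Suppose $|z-z'|^2<\tau_1$. By (P1), one of the lines $zz'$ is longer than $\tau_2$. Dropping all interactions, Lemma 4(b) bounds the sum over $z'$ by $C|z|^{-4}\tau_1\tau_2^{-1}\log\tau_2$. The sum over $z\in\mathcal A$ is negligible.

(ii) Suppose $|z'|^2<\tau_1$. For the last pair, argue as in (i). For the other pairs the sum over $z'$ is at most $C\tau_1|z|^{-6}$. Both contributions are negligible.

(iii) Otherwise, all four lines satisfy $|x_e|^2\ge\tau_0^{1+\varepsilon}$. By Lemma 5, configurations with a line of length at most $2\tau_0$ are negligible. In the others, (P2) shows that the interaction contains $\phi^0_{\tau_0}\phi^z_{\tau_0}\phi^{z'}_{\tau_0}$. These three factors use disjoint sets of contacts, because the lines are longer than $2\tau_0$. By Lemma 5 and (2), the contribution is, up to a negligible error, at most
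$$C\beta^2p(\tau_0)^3\sum_{z\in\mathcal A}\ \sum_{|z'|^2,\,|z-z'|^2\ge\tau_1}\big(|z|^{-2}|z'|^{-2}+|z'|^{-4}\big)|z-z'|^{-4}.$$
The inner sum is at most $C|z|^{-4}\varepsilon T$, and $\sum_{\mathcal A}|z|^{-4}\le C\varepsilon T$. This proves (17).

Now set $K=20/c_1$ and $\varepsilon=\min\{1/10,\,1/(C_1K^2)\}$, and then take $\beta$ small. Suppose that $\tau_0\ge e^{K/\beta}$ and $p(\tau_0)\le K/(\beta\log\tau_0)$. We claim that $p(\tau_6)\le p_*:=K/(\beta\log\tau_6)$.

This is clear if $p(\tau_2)\le p_*$. Otherwise $p_*<p(\tau_2)\le p(\tau_0)\le(1+6\varepsilon)p_*$, and (17) gives
$$p(\tau_6)/p_*\le1+6\varepsilon-12\varepsilon+2\varepsilon+C_\varepsilon\tau_0^{-c_\varepsilon}\log\tau_0\le1.$$
The supposition holds at $\tau_0=e^{K/\beta}$, since $p\le1$. Iteration and monotonicity give $p(\tau)\le\min\{1,2K/(\beta\log\tau)\}$ for $1<\tau\le\xi$. ∎

### 4.5. Conclusion of the proof

**Step 1: the derivative.** The function $\partial_\lambda(\lambda G)$ counts paths with a marked time, that is, interacting pairs of paths from the mark. Apply (6) to their contacts at positive times.

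The parts before the selected contact form a closed path $\ell$, which we translate to be based at $0$. It carries the mark at a time $m\in\{1,\dots,|\ell|-1\}$ and has weight $\frac\beta{1-\beta}w(\ell)$. One of the remaining parts interacts with $\ell[1,|\ell|]$, and the other with $\ell[m,|\ell|]$. They do not interact with each other. With $\check\Gamma(x)=\Gamma(-x)$, (8) gives
$$\partial_\lambda(\lambda G)=G*V_\lambda*G,\qquad V_\lambda=\delta_0-\frac\beta{1-\beta}\sum_{\ell,m}w(\ell)\,\check\Gamma_{\ell[1,|\ell|]}*\Gamma_{\ell[m,|\ell|]}.$$
By (11) the series converges in $\ell^1$, locally uniformly in $\lambda$. Since $|\ell|\ge2$, we have $V_\lambda-\delta_0=O(\lambda^2)$.

Taking Fourier transforms, $u=\lambda\hat G(k)$ solves $u'=\lambda^{-2}\hat V_\lambda u^2$. It is non-zero for small $\lambda>0$, so it never vanishes. Also $1/u=1/\lambda-8\hat D+O(\lambda)$ as $\lambda\to0$. Hence
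$$1/\hat G=1-8\lambda\hat D-\lambda\int_0^\lambda(\hat V_{\lambda'}-1)\frac{d\lambda'}{\lambda'^2}.$$
Subtracting the case $k=0$ yields (3), with
$$\rho=\lambda\int_0^\lambda\big(V_{\lambda'}-\hat V_{\lambda'}(0)\delta_0\big)\frac{d\lambda'}{\lambda'^2}.$$

**Step 2: resumming the ends.** In $\Gamma_A$, with $z_0=0$, write $\delta_{z_N}=\delta_0+\sum_{i\le N}(\delta_{z_i}-\delta_{z_{i-1}})$. Then sum over the pieces after $\eta_i$, using (8) and (11):
$$\Gamma_A=\mathrm{Es}(A)\delta_0+\sum_{N\ge1}(-1)^N\sum_{\text{chains}}\mathrm{wt}\cdot\mathrm{Es}(\eta_N)\,(\delta_{z_N}-\delta_{z_{N-1}}).$$
Insert this for both chains in $V$. Denote the chain from $\ell[1,|\ell|]$ with primes. The term $N=N'=0$ is a multiple of $\delta_0$, and all others have total mass zero. So $V-\hat V(0)\delta_0$ is the sum of the terms with $(N,N')\ne(0,0)$.

Cut $\ell$ at its base and at the contacts $z_1,z_1'$, when these exist. All the lines together then form the ladder on
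$$(x_1,\dots,x_n)=(z'_{N'},\dots,z'_1,z_0,z_1,\dots,z_N),\qquad n=N+N'+1.$$
Each term is $(-1)^n$ times a non-negative weight times the measure
$$\theta=\begin{cases}\delta_{x_n-x_1}-\delta_{x_{n-1}-x_1}&N'=0,\\ \delta_{x_n-x_1}-\delta_{x_n-x_2}&N=0,\\ \delta_{x_n-x_1}-\delta_{x_{n-1}-x_1}-\delta_{x_n-x_2}+\delta_{x_{n-1}-x_2}&N,N'\ge1.\end{cases}$$

Let $\lambda_j$ be the smaller of $\lambda$ and the solution of $\xi(\lambda')=2^j$. Let $\rho_{j,n}$ be the contribution to $\rho$ from ladders with $n$ vertices and $\lambda'\in[\lambda_{j-1},\lambda_j]$. It is symmetric. Put $E_{j,n}=\rho_{j,n}*S$, which vanishes if $2^{j-1}\ge\xi(\lambda)$.

**Step 3: the weight of a ladder.** Fix $j$ with $\lambda_{j-1}<\lambda_j$. From now on $w$, $G$, $\mathbb P$, $p$ and $\xi$ refer to the parameter $\lambda_j$, so that $2^{j-1}<\xi\le2^j$.

For $\lambda'\in[\lambda_{j-1},\lambda_j]$, path weights are at most their values at $\lambda_j$. Each factor $\mathrm{Es}$ is at most $4$ times its value at $\lambda_j$. Keeping the dependence on $\lambda'$ only in $w(\ell)$, each position of the mark receives the weight
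$$\lambda\int_{\lambda_{j-1}}^{\lambda_j}\Big(\frac{\lambda'}{\lambda_j}\Big)^{|\ell|}\frac{d\lambda'}{\lambda'^2}\le C\min\Big\{\frac1{|\ell|-1},\frac{L(\xi)}{\xi^2}\Big\}.\tag{18}$$
Here we used Lemma 4(a) and $\lambda\le C\lambda_j$. The latter holds because either $\lambda_j=\lambda$ or $\chi(\lambda_j)\ge4$.

Fix $N,N'$ and the vertices. Let $U$ be the total weight in $\rho_{j,n}$, and $U_e$ the part with the mark on the line $e$ of $\ell$. We bound $U_e$ in two ways.

First, drop all interactions between lines. The marked line contributes at most $G*G(x_e)\le C\xi\langle x_e\rangle h_\xi(x_e)$. By (18),
$$U_e\le(C\beta)^nL(\xi)\frac{\langle x_e\rangle}\xi\prod_{e''}\tilde h(x_{e''}).\tag{19}$$

Second, let $\tau_*=\min\{\xi,\min_{e''}\langle x_{e''}\rangle\}$. We claim that
$$U_e\le(C\beta)^nL(\tau_*)^{-2}\prod_{e''}\tilde h(x_{e''}).\tag{20}$$
The marks have total weight at most $C$ by (18), so this is clear if $\tau_*<6$. Otherwise put $\tau=\tau_*/3$. Every line then has length at least $3\tau$. The marks within $\tau$ steps of a vertex have total weight at most $C\tau L(\xi)/\xi^2\le CL(\tau_*)^{-2}$, as required.

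For the other marks, let $z=z_1$ if $N\ge1$, and $z=z_1'$ if $N=0$. Write each factor $\mathrm{Es}$ as an expectation over a free arm. We check that the interaction contains $\phi^{z_0}_\tau\phi^z_\tau$.

- At $z_0$, arms 1 and 3 are the start and end of $\ell$. Arms 2 and 4 are the starts of $\eta'_1$ and $\eta_1$, or the free arm when the chain is empty. The pair $(1,3)$ and the returns come from $w(\ell)$. The other pairs come from the first factor $H$ of each chain, or from $\mathrm{Es}$.
- At $z$, arms 1 and 2 are the two sides of $\ell$. Arm 3 is the end of the first piece, and arm 4 is the start of the second piece or the free arm. The pair $(1,2)$ comes from $w(\ell)$. The pairs $(1,3)$, $(2,3)$ and the returns come from the first factor $H$. The pair $(3,4)$ comes from the second factor $H$, or from $\mathrm{Es}$.

The two sets of contacts are disjoint, and neither depends on the position of the mark. Drop all other interactions between lines. Apply Lemma 5, with $\varepsilon=1/10$, to the at most eight lines meeting $z_0$ or $z$. We gain the factor $p(\tau)^2+C\tau^{-c}$, which is at most $CL(\tau_*)^{-2}$ by Lemma 6. This proves (20).

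Let $R$ be the diameter of the set of vertices. Some line has $|x_{e''}|\ge R/n$. Also $L(\xi)\le L(\tau_*)(\xi/\tau_*)^\beta$, and
$$(\xi/\tau_*)^{2\beta}\le(1+R/\xi)^{1/40}\sum_{e'}(\xi/\langle x_{e'}\rangle)^{1/40}.$$
The geometric mean of (19) and (20), with weights $1/10$ and $9/10$, therefore gives
$$U\le\frac{(C\beta)^n}{L(\xi)^{3/2}}\Big(1+\frac R\xi\Big)^{-3/2}\sum_{e\subset\ell}\sum_{e'}\Big(\frac{\langle x_e\rangle}\xi\Big)^{1/10}\Big(\frac\xi{\langle x_{e'}\rangle}\Big)^{1/40}\prod_{e''}\langle x_{e''}\rangle^{-2}.$$

Let $J$ be the product of $\langle x_2-x_1\rangle^{1/10}$, if $N'\ge1$, and $\langle x_n-x_{n-1}\rangle^{1/10}$, if $N\ge1$. Let $a\in\{1/10,1/5\}$ be its total exponent. If one chain is empty, $\ell$ is the double line at that end, so the mark supplies the end factor missing from $J$. In all cases Lemma 3 with $\kappa=1/10$ applies to $UJ$. For $i<i'$ it gives
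$$\sum_{x_{i'}-x_i=u}UJ\le\frac{(C\beta)^n}{L(\xi)^{3/2}}\langle u\rangle^a\,\Xi(u),\qquad\Xi(u)=\langle u\rangle^{-6}\Big(\frac{\langle u\rangle}\xi\Big)^{3/40}\Big(1+\frac{|u|}\xi\Big)^{-3/2}.\tag{21}$$

**Step 4: convolution with $S$.** Fix $y$, and let $\psi(u)$ be the average of $S(y-\sigma u)$ over the lattice symmetries $\sigma$. By symmetry, $E_{j,n}(y)=\sum_u\rho_{j,n}(u)\psi(u)$. We bound $\theta(\psi)=\sum_u\theta(u)\psi(u)$. Note that $\theta$ is a sum of at most two dipoles whose displacement is the shortest end step appearing in $J$.

*Ladders with $R\le|y|/10$.* We may assume $|y|\ge10$, since otherwise $\theta=0$. Third differences of $\psi$ are $O(|y|^{-5})$ for $|u|\le|y|/2$. As $\psi$ is symmetric and harmonic at $0$, we have $\psi(\pm e_i)=\psi(0)$. By reflection, $\nabla_i\nabla_k\psi(0)=-\nabla_i\nabla_k\psi(-e_i)$ for $i\ne k$. So all second differences at $0$ are $O(|y|^{-5})$, and $|\nabla\psi(u)|\le C\langle u\rangle^2|y|^{-5}$ for $|u|\le|y|/2$. Hence
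$$|\theta(\psi)|\le CJ\langle R\rangle^{3-a}\langle y\rangle^{-5}.$$
Apply (21) to a pair of vertices realising the diameter. Apart from the prefactor in (21), these ladders contribute at most
$$\langle y\rangle^{-5}\sum_{|u|\le|y|}\langle u\rangle^3\,\Xi(u).\tag{22}$$

*Ladders with $R>|y|/10$.* We use $|S(v)-S(v')|\le C|v-v'|^a(\langle v\rangle^{-2-a}+\langle v'\rangle^{-2-a})$. It gives
$$|\theta(\psi)|\le CJ\sum_{\sigma,u}\langle y-\sigma u\rangle^{-2-a},$$
where $u$ runs over the two or four points in the formula for $\theta$. If $|y-\sigma u|\ge|y|/2$, apply (21) to a pair realising the diameter. Otherwise $u\ne0$, and we apply (21) to the pair defining $u$. Apart from the prefactor, the contribution is at most
$$\langle y\rangle^{-2-a}\sum_{|u|>|y|/10}\langle u\rangle^a\,\Xi(u)+\sum_{|y-u|<|y|/2}\langle u\rangle^a\,\Xi(u)\langle y-u\rangle^{-2-a}.\tag{23}$$

Both (22) and (23) are at most $C\langle y\rangle^{-4}\min\{(\langle y\rangle/\xi)^{3/40},\xi/\langle y\rangle\}$. There are $n$ choices of $(N,N')$, and $L(\xi)\asymp1+\beta j$. This proves the first claim in (4).

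Finally, $\rho_{j,2}$ is a symmetric non-negative combination of the measures $\delta_u-\delta_0$, so $\hat\rho_{j,2}\le0$. Since $(1-\hat D)\hat E_{j,2}=\hat\rho_{j,2}$ and $E_{j,2}\in\ell^1$, continuity at $k=0$ gives $\sum_yE_{j,2}(y)\le0$. ∎

## 5. Proof of Lemma 2, with Banach algebras

For $r\in[1,\infty]$ put
$$\|g\|_{(r)}=\sum_x|g(x)|+\sup_x\,\langle x\rangle^4(1+|x|/r)|g(x)|.$$
For $r=\infty$ this is equivalent to the norm of [BHK18]. Splitting each convolution at $|y|=|x|/2$ gives, uniformly in $r$,
$$\|g*g'\|_{(r)}\le C\|g\|_{(r)}\|g'\|_{(r)},\qquad h_r*|g|\le C\|g\|_{(r)}h_r,\qquad\langle\cdot\rangle^{-3}*|g|\le C\|g\|_{(r)}\langle\cdot\rangle^{-3}.\tag{24}$$

We have $S_\mu=S*(\delta_0-\pi_\mu)$, where $\pi_\mu=(1-\mu)\sum_{n\ge1}\mu^{n-1}D^{*n}$. Since $\|D^{*n}\|_{(r)}\le C(1+\sqrt n/r)$, we get $\|\pi_\mu\|_{(\xi)}\le C$. In particular $|\nabla S_\mu(x)|\le C\langle x\rangle^{-3}$, as stated in Section 3.

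*Proof of (a).* Let $E=\rho*S$. By (4),
$$\sum_y|E(y)|\le C\sum_{j\ge1}\frac{\beta^2}{(1+\beta j)^{3/2}}\le C\beta,\qquad|E(y)|\le C\beta^2\langle y\rangle^{-4}(1+|y|/\xi)^{-1}.\tag{25}$$
Convolving (3) with $S_\mu$ gives
$$G*\big(\nu\delta_0-E*(\delta_0-\pi_\mu)\big)=S_\mu.\tag{26}$$
By (1), (24) and (25), the bracket is within $C\beta$ of $\delta_0$ in $\|\cdot\|_{(\xi)}$. A Neumann series inverts it, so $G=S_\mu+S_\mu*g$ with $\|g\|_{(\xi)}\le C\beta$. Now (24) gives $f(\lambda)\le C\beta$.

*Proof of (b).* Let $\lambda\uparrow\lambda_c$ along a sequence on which every $E_{j,n}(y)$ converges. By dominated convergence the limits satisfy (4), and $E$ converges in $\ell^1$. The limit satisfies (25) with $\xi=\infty$. Moreover $|G*E|\le C\langle\cdot\rangle^{-2}$ uniformly, and $\pi_\mu*\langle\cdot\rangle^{-2}\to0$ pointwise. So (26) becomes
$$8\lambda_cG_{\lambda_c}=S+G_{\lambda_c}*E.\tag{27}$$

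By (a), $G_{\lambda_c}=(1+O(\beta))S$. Using (24), the pointwise bound in (25), and the gradient bound on $S$,
$$G_{\lambda_c}*E(x)=S*E(x)+O(\beta^2)S(x)=S(x)\Big(\sum_{|y|\le|x|/2}E(y)+O(\beta^2)\Big).$$
We bound the last sum from above using (4).

- The terms with $n\ge3$ have total $\ell^1$ norm $O(\beta^2)$.
- For $n=2$ and $2^j\le\langle x\rangle$, the full sum over $y$ is non-positive. So the restricted sum is at most $C\beta^22^j/\langle x\rangle$.
- For $n=2$ and $2^j>\langle x\rangle$, the restricted sum is at most $C\beta^2(\langle x\rangle/2^j)^{1/20}$.

Summing over $j$ gives at most $C\beta^2$. Hence $8\lambda_cG_{\lambda_c}\le(1+C\beta^2)S$.

It remains to prove convergence. Let $B$ be the closure of the finitely supported functions in $\|\cdot\|_{(\infty)}$. It is a closed algebra. By (4), each $E_{j,n}$ lies in $B$ and their norms are summable, so $E\in B$. Iterating (27) gives $G_{\lambda_c}=S*g$ with $g=(8\lambda_c\delta_0-E)^{-1}\in B$. For finitely supported $g$ we have $S*g(x)/S(x)\to\sum g$. By (24), this extends to all $g\in B$. ∎

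### Remarks

1. The proof also covers the subcritical regime. For $d=4$ and every $\lambda<\lambda_c$ it gives $|G_\lambda-S_\mu|\le C\beta h_\xi$.

2. With $t=1-\lambda/\lambda_c$, Lemma 4(a) gives $\chi\le Ct^{-1}(1+\beta\log(1/t))$ for $d=4$. The predicted power of the logarithm is $1/4$. This is proved for the continuous-time model in [BBS15b], but not here.

3. One expects $|x|^{2-d}$ decay for all $d\ge4$ and all $\beta\in(0,1]$. We have not proved this. We use small $\beta$ to sum over ladders, to start the induction in Lemma 6, and to close the bootstrap. In particular, the strictly self-avoiding walk on $\mathbb Z^4$ is not covered.

## References

[A85] M. Aizenman, The intersection of Brownian paths as a case study of a renormalization group method for quantum field theory. *Comm. Math. Phys.* 97 (1985).

[AD21] M. Aizenman, H. Duminil-Copin, Marginal triviality of the scaling limits of critical 4D Ising and $\varphi^4_4$ models. *Ann. of Math.* 194 (2021).

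[BBS15a] R. Bauerschmidt, D. Brydges, G. Slade, Critical two-point function of the 4-dimensional weakly self-avoiding walk. *Comm. Math. Phys.* 338 (2015).

[BBS15b] R. Bauerschmidt, D. Brydges, G. Slade, Logarithmic correction for the susceptibility of the 4-dimensional weakly self-avoiding walk: a renormalisation group analysis. *Comm. Math. Phys.* 337 (2015).

[BFF84] A. Bovier, G. Felder, J. Fröhlich, On the critical properties of the Edwards and the self-avoiding walk model of polymer chains. *Nucl. Phys. B* 230 (1984).

[BHK18] E. Bolthausen, R. van der Hofstad, G. Kozma, Lace expansion for dummies. *Ann. Inst. H. Poincaré Probab. Statist.* 54 (2018); arXiv:1512.01481.

[BS85] D. Brydges, T. Spencer, Self-avoiding walk in 5 or more dimensions. *Comm. Math. Phys.* 97 (1985).

[DMPS26] H. Duminil-Copin, A. Markar, R. Panis, G. Slade, A random walk approach to high-dimensional critical phenomena. arXiv:2605.21438.

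[DP24] H. Duminil-Copin, R. Panis, An alternative approach for the mean-field behaviour of weakly self-avoiding walks in dimensions $d>4$. arXiv:2410.03649.

[FF85] G. Felder, J. Fröhlich, Intersection properties of simple random walks: a renormalization group approach. *Comm. Math. Phys.* 97 (1985).

[H08] T. Hara, Decay of correlations in nearest-neighbor self-avoiding walk, percolation, lattice trees and animals. *Ann. Probab.* 36 (2008).

[IM94] D. Iagolnitzer, J. Magnen, Polymers in a weak random potential in dimension four: rigorous renormalization group analysis. *Comm. Math. Phys.* 162 (1994).

[L89] G. Lawler, The infinite self-avoiding walk in high dimensions. *Ann. Probab.* 17 (1989).

[L91] G. Lawler, *Intersections of Random Walks*. Birkhäuser, 1991.

[LL10] G. Lawler, V. Limic, *Random Walk: A Modern Introduction*. Cambridge University Press, 2010.

[LS24] Y. Liu, G. Slade, Gaussian deconvolution and the lace expansion. arXiv:2310.07635.

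[LS26] Y. Liu, G. Slade, Crossover from subcritical to critical decay: random walk, self-avoiding walk, percolation. arXiv:2605.15545.

[MS93] N. Madras, G. Slade, *The Self-Avoiding Walk*. Birkhäuser, 1993.

[S87] G. Slade, The diffusion of self-avoiding random walk in high dimensions. *Comm. Math. Phys.* 110 (1987).

[S22] G. Slade, A simple convergence proof for the lace expansion. arXiv:2006.11241.

[S23] G. Slade, The near-critical two-point function and the torus plateau for weakly self-avoiding walk in high dimensions. arXiv:2008.00080.
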